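# The energy-critical NLS on compact three-manifolds: large data and subexponential growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Ionescu–Pausader theorem for the defocusing quintic NLS on $\mathbb T^3$ to a class of closed three-manifolds that contains all Zoll manifolds and $\mathbb S^2\times\mathbb S^1$. On every rectangular torus, including the square one, we replace the exponential bound on higher Sobolev norms by $\exp(C|t|^{4/7})$. On Diophantine tori we obtain a polynomial bound. All results hold for arbitrarily large energy.

## 1. Results

On a smooth closed Riemannian three-manifold $M$, consider
$$(i\partial_t+\Delta)u=F(u):=|u|^4u,\qquad u(0)=u_0\in H^1(M),\tag{1.1}$$
with energy $E(u)=\int\frac12|\nabla u|^2+\frac16|u|^6$.

### Known results

Ionescu and Pausader [IP] proved global well-posedness on $\mathbb T^3$, building on [CKSTT, HTT]. This was extended to rectangular tori [St], to the round $\mathbb S^3$ [PTW], and to the energy-critical equation on tori of every dimension [K]. On Zoll manifolds [H] and on $\mathbb S^2\times\mathbb S^1$ [HS], global existence was known for small data. The large-data Zoll problem is raised in both [IP] and [PTW].

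Iterating [IP] gives $\|u(t)\|_{H^s}\lesssim e^{C|t|}$. I know of no better bound on the square torus, even for small energy. Deng [D] proved a polynomial bound on generic irrational tori for small energy. He noted that his method fails on rational tori, and asked whether the smallness assumption can be removed. The recent four-dimensional analogue [4D] also assumes small energy.

### New results

Let $P_N$, $N\in\{1,2,4,\dots\}$, be smooth Littlewood–Paley projections for $\sqrt{-\Delta}$, and put $k_N(t)=N^{-3}\|e^{it\Delta}P_N\|_{L^1\to L^\infty}$. We use two linear hypotheses.

* **(S)** For some $p\in(4,5)$, $\|e^{it\Delta}P_Nf\|_{L^p([0,1]\times M)}\lesssim N^{3/2-5/p}\|f\|_2$.
* **(E)** $k_{N_n}(t_n)\to0$ whenever $t_n\to0$ and $N_n^2|t_n|\to\infty$.

Let $V^q(I)$ be the space of $u\in C(I;H^1)$ for which $e^{-it\Delta}u$ has finite $q$-variation in $H^1$. Its norm is the supremum norm plus that variation. Write $V=V^2$.

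**Theorem 1.** *Assume (S) and (E). For every $u_0\in H^1(M)$, (1.1) has a unique global solution that lies in $V(I)$ for all compact intervals $I$. It conserves mass and energy and depends continuously on $u_0$. For $|I|\le1$,*
$$\|u\|_{V(I)}+\|u\|_{L^{10}(I\times M)}\le C(\|u_0\|_{H^1}).$$
*The hypotheses hold on rectangular tori, on all three-dimensional Zoll manifolds, and on the product of any Zoll surface with any circle.*

Here Zoll means that all geodesics are simple and closed with a common minimal period. Existence and continuous dependence in fact hold in $V^q$ for some $q<2$. On tori $V^q\subset X^1\subset V$, so Theorem 1 contains the theorem of [IP].

**Theorem 2.** *Let $M=\prod_{j=1}^3\mathbb R/2\pi\ell_j\mathbb Z$ be any rectangular torus, and let $\|u_0\|_{H^1}\le A$.*

*(a) There is $C=C(M,A)$ such that, if $N(T)\ge\exp(CT^{4/7})$, then*
$$\sup_{|t|\le T}\|P_{>N(T)}u(t)\|_{H^1}\to0\qquad(T\to\infty).$$

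*(b) If $s>1$ and $u_0\in H^s$, then, with $C=C(M,A,s)$,*
$$\|u(t)\|_{H^s}\le(2+\|u_0\|_{H^s})^C\exp(C|t|^{4/7}).$$

**Theorem 3.** *Suppose also that, for some $c,\tau>0$, $|\ell_1^2/\ell_2^2-a/q|\ge cq^{-\tau}$ for all $a\in\mathbb Z$ and $q\ge1$. For $s>1$ there is $\kappa=\kappa(M,s)$, independent of $A$, such that*
$$\|u(t)\|_{H^s}\le C(M,A,s)\big(\|u_0\|_{H^s}+|t|^\kappa\big).$$

The Diophantine condition holds for almost every torus. Thus Theorem 3 removes the smallness assumption in [D], with an exponent that we do not compute. We do not claim that $4/7$ is optimal.

**Conventions.** $K,L,N$ are dyadic. The projection $P_{\le N}$ is the identity at frequencies $\le N$ and vanishes at frequencies $\ge2N$. We set $P_{\le N}=0$ for $N<1$, and $Du=(u,\nabla u)$. For $\chi$ in a bounded subset of $C_c^\infty(\mathbb R)$, we use the standard kernel bounds
$$|\nabla_x^j\chi(-\Delta/N^2)(x,y)|\lesssim N^{3+j}(1+Nd(x,y))^{-4}\tag{1.2}$$
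and the resulting Bernstein inequalities; see [BGT, §2].

## 2. Local theory from (S)

Throughout this section $|I|\le1$. Since $p<5$, we can fix $\rho\in(2,3)$ with
$$(10-p)/\rho>3p/2-5.\tag{2.1}$$
An *atom* is a function $\sum_k1_{J_k}e^{it\Delta}f_k$, with disjoint intervals $J_k$ and $\sum\|f_k\|_{H^1}^\rho\le1$. Every $u\in V(I)$ is a sum $\sum\lambda_jv_j$ of atoms with $\sum|\lambda_j|\lesssim\|u\|_V$. This is the embedding $V^2\subset U^\rho$; see [HHK].

For each $K$, cover $M$ by boundedly overlapping balls $B$ of radius $K^{-1}$, and partition $\mathbb R$ into intervals $J$ of length $K^{-2}$. Let $\mathcal Q_K$ be the family of cells $Q=(J\cap I)\times B$. Define
$$[w]_Q=\Big(K^2\int_{J\cap I}\|w(t)\|_{L^2(B)}^\rho dt\Big)^{1/\rho},\quad X_K(w)=\|[w]_Q\|_{\ell^{10}(\mathcal Q_K)},\quad\|w\|_X=\|X_K(w)\|_{\ell^{10}_K}.$$
By Hölder's inequality and bounded overlap, for $q\ge\rho$,
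$$\|[w]_Q\|_{\ell^q(\mathcal Q_K)}\lesssim K^{5/q-3/2}\|w\|_{L^q_{t,x}},\qquad\sum_{Q\in\mathcal Q_K}[w]_Q^\rho\lesssim K^2|I|\,\|w\|_{L^\infty L^2}^\rho.\tag{2.2}$$
Write $a_K=K^{-1/2}|P_Ku|$ and $m(K,N)=\min(K/N,N/K)$.

**Lemma 2.1.** *There is $\sigma>0$ such that, if $u$ is an atom or $\|u\|_V\le1$, then*
$$X_K(DP_Nu)\lesssim m(K,N)^\sigma+K^{-\sigma},\qquad\|Du\|_X\lesssim1,\qquad\sum_K\sum_{Q\in\mathcal Q_K}\sup_Qa_K^p\lesssim1.$$

*Proof.* By Minkowski's inequality and $\rho<p$, it suffices to treat $u=e^{it\Delta}f$ with $\|f\|_{H^1}=1$. The last estimate follows from (S), Bernstein, and the embedding $W^{1,p}\subset L^\infty$ on each rescaled four-dimensional cell.

We next prove a local smoothing bound. Suppose $f$ has frequencies $\gtrsim N\ge K$. For large $K$, take normal coordinates $y$ at the centre of $B$, and let $\psi$ be $(|y|^2+K^{-2})^{1/2}$ times a fixed cutoff. Then
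$$|\nabla\psi|\lesssim1,\qquad\operatorname{Hess}\psi\ge cK1_B-C,\qquad|\Delta^2\psi|\lesssim K^3.$$
Integrate over $J$ the Morawetz identity
$$\frac d{dt}\operatorname{Im}\int\bar u\,\nabla\psi\cdot\nabla u=2\int\operatorname{Hess}\psi(\nabla u,\nabla\bar u)-\frac12\int\Delta^2\psi\,|u|^2.$$
Since $\|u\|_2\lesssim N^{-1}$, we get $K^2\iint_Q|Du|^2\lesssim K/N+1/K$. This is trivial for bounded $K$. Hence
$$[Du]_Q\lesssim(K/N+1/K)^{1/\rho}.\tag{2.3}$$

Now take general $f$. By (2.2) and (S),
$$\|[DP_Nu]_Q\|_{\ell^p(\mathcal Q_K)}\lesssim(N/K)^{3/2-5/p}\|P_Nf\|_{H^1}.$$
This suffices for $N\le K$. For $K\le N\le K^2$, interpolate it with (2.3) and use (2.1). In both cases
$$X_K(DP_Nu)\lesssim m(K,N)^\sigma\|P_Nf\|_{H^1}.$$
Finally, (2.3) and the second bound in (2.2) give $X_K(DP_{>K^2}u)^{10}\lesssim K^{3-10/\rho}$, a negative power of $K$. Young's inequality sums these estimates. ∎

We record a consequence. Let $v$ be a free solution at frequency $\sim N$, with $\|v\|_{H^1}\lesssim1$ and $|Dv|\lesssim\lambda N^{3/2}$ on $I\times M$. By (S) and Bernstein, $\|Dv\|_{L^5_{t,x}}\lesssim N^{1/2}$, so $\|Dv\|_{L^{10}_{t,x}}\lesssim\lambda^{1/2}N$. Therefore
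$$X_K(Dv)\lesssim\min\big(m(K,N)^\sigma+K^{-\sigma},\ \lambda^{1/2}N/K\big).\tag{2.4}$$

Fix $r\in(4p/5,4)$, so that $r>3$. Decrease $\sigma$ so that $\frac1r+\frac3{4+2\sigma}\ge1$. The next lemma is a form of Hedberg's splitting argument.

**Lemma 2.2.** *Let $0\le a_K\le\alpha$ be any numbers. For $0<q<4$ and every $L$,*
$$\Big(\sum K^{1/2}a_K\Big)^4\lesssim\alpha^{4-q}\sup_KK^2a_K^q,\tag{2.5}$$
$$\Big(\sum K^{1/2}a_K\Big)^3\sum_{K\ge L}K^{1/2}a_K\lesssim\alpha^{4-r}\sup_K\min(1,K/L)^\sigma K^2a_K^r.\tag{2.6}$$

*Proof.* Normalize $\alpha=1$ and call the supremum $G$. For (2.5), split the sum at $K=G^{1/2}$.

For (2.6), let $K_0>0$ solve $\min(1,K_0/L)^\sigma K_0^2=G$. Then $a_K\le\min(1,(K_0/K)^{2/r})$, so the full sum is $\lesssim K_0^{1/2}$. This suffices if $K_0\ge L$. Otherwise $K_0=L(G/L^2)^{1/(2+\sigma)}$, and the last sum is $\lesssim L^{1/2}(G/L^2)^{1/r}$. The product is $\lesssim G$ by the choice of $\sigma$. ∎

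Hölder's inequality over the cells gives
$$\iint K^2a_K^{4p/5}|w||w'|\lesssim\Big(\sum_{Q\in\mathcal Q_K}\sup_Qa_K^p\Big)^{4/5}X_K(w)X_K(w').\tag{2.7}$$
Define
$$\|u\|_Z^4=\sup_{v,v'\text{ atoms}}\iint|u|^4|Dv||Dv'|,\qquad\Theta_\delta(u;I)=\sum_KK^2\big|\{t\in I:\|a_K(t)\|_\infty>\delta\}\big|.$$
Using (2.7), Lemma 2.1, and (2.5) with $q=4p/5$ and $q=2p/5$, we get
$$\|u\|_Z+\|u\|_{L^{10}_{t,x}}\lesssim\|u\|_V.$$
Next take $q=r$, put $\varepsilon=r-4p/5$, and use $a_K^r\le\delta^\varepsilon a_K^{4p/5}+\alpha^r1_{a_K>\delta}$. This gives
$$\|u\|_Z^4\lesssim\delta^\varepsilon\|u\|_V^{4-\varepsilon}+\|u\|_{L^\infty H^1}^4\Theta_\delta(u;I).\tag{2.8}$$
For $u\in V(I)$ with $I$ compact, only finitely many $K$ contribute to $\Theta_\delta$, because $u(I)$ is compact in $H^1$. So $\|u\|_{Z(J)}\to0$ as $|J|\to0$.

Let $\mathcal IG=\int_{t_0}^te^{i(t-s)\Delta}G(s)\,ds$. Duality in $H^1$ gives
$$\|\mathcal IG\|_{V^{\rho'}}\lesssim\sup_{v\text{ atom}}\iint|DG||Dv|.\tag{2.9}$$
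By Hölder's inequality,
$$\begin{aligned}\|\mathcal IF(u)\|_{V^{\rho'}}&\lesssim\|u\|_Z^4\|u\|_V,\\ \|\mathcal I(F(u)-F(\tilde u))\|_{V^{\rho'}}&\lesssim(\|u\|_Z+\|\tilde u\|_Z)^3(\|u\|_V+\|\tilde u\|_V)\|u-\tilde u\|_V.\end{aligned}\tag{2.10}$$
The first bound, applied on short intervals, also shows that $\mathcal IF(u)$ is continuous in $H^1$.

Choose $\eta$ with $\eta^3(1+\|u_0\|_{H^1})\ll1$, and then $I$ with $\|e^{it\Delta}u_0\|_{Z(I)}\le\eta$. The Duhamel map is a contraction on the $V$-ball of radius $\eta$ about $e^{it\Delta}u_0$. This gives local existence and Lipschitz dependence in $V^{\rho'}$. Applying (2.10) on short intervals gives uniqueness in $V$.

Mass is conserved because $u\in CH^1\cap C^1H^{-1}$. For the energy, put $P=P_{\le N}$. Up to sign, $\frac d{dt}E(Pu)$ is the imaginary part of
$$\langle\nabla F(Pu),\nabla Pu\rangle-\langle\nabla F(u),\nabla P^2u\rangle+\langle F(Pu)-PF(u),PF(u)\rangle.$$
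Interpolation between $CH^1$ and $V^{\rho'}$ shows that $Pu$ and $P^2u$ converge to $u$ in $V$, hence in $Z$ and $L^{10}_{t,x}$. So the time integral tends to zero as $N\to\infty$, and energy is conserved.

Suppose $\|u\|_{L^\infty H^1}\le A$, and fix $\delta=\delta(A)$ small. On intervals where $A^4\Theta_\delta\ll1$, the bounds (2.8), (2.10) and a continuity argument give $\|u\|_V\lesssim A$. Since $\Theta_\delta$ is additive in the interval,
$$\Theta_\delta(u;I)\le B\quad\Longrightarrow\quad\|u\|_{V(I)}\le C(A,B).\tag{2.11}$$

## 3. The large-data bound

**Proposition 3.1.** *Assume (S) and (E). There are $B(A)$ and $\tau(A)>0$ such that every solution $u\in V(I)$ with $\|u\|_{L^\infty H^1}\le A$ and $|I|\le\tau(A)$ satisfies $\Theta_\delta(u;I)\le B(A)$.*

This proves the global assertions of Theorem 1. Indeed, the conservation laws and (2.11) bound the $V$ norm up to any finite endpoint. The solution then has an $H^1$ limit there and can be continued.

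We use the theorem of [CKSTT]: on $\mathbb R^3$, data of $\dot H^1$ norm at most $A$ give a global, energy-conserving solution $U$ that scatters in $\dot H^1$ and satisfies $\|U\|_{L^{10}_{t,x}}\le C(A)$.

Euclidean frames and extinction come from [IP]. The use of weak limits of nonlinear solutions and of their scattering data follows [K]. We finish by counting with Bessel's inequality, which avoids induction on energy.

A *frame* is a sequence $(N_n,t_n,x_n)$ with $N_n\to\infty$. Put $R_nf(y)=N_n^{-1/2}f(\exp_{x_n}(y/N_n))$.

**Lemma 3.2.**

*(i) Suppose $f_n$ is bounded in $H^1$ and $R_nf_n\to f$ in $L^2_{\rm loc}$. Then $\|f\|_{\dot H^1}\le\liminf\|f_n\|_{H^1}$. If $\chi_n\to\chi$ in $C_c^\infty(\mathbb R)$, then $R_n\chi_n(-\Delta/N_n^2)f_n\to\chi(-\Delta)f$ locally uniformly.*

*(ii) Let $u_n$ be solutions bounded in $V(I_n)$, with $t_n\in I_n$ and $|I_n|\le1$. Along a subsequence there is a global Euclidean solution $U$ such that*
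$$R_nu_n(t_n+s_nN_n^{-2})\to U(s)\quad\text{in }L^2_{\rm loc}$$
*whenever $s_n\to s\in\mathbb R$ and $t_n+s_nN_n^{-2}\in I_n$.*

*Proof.* The rescaled metrics converge smoothly to the Euclidean metric on compact sets. The norm bound in (i) is lower semicontinuity.

Rescaled solutions, linear or nonlinear, are bounded in $H^1_{\rm loc}$, with time derivatives bounded in $H^{-1}_{\rm loc}$. Extend them constantly in time beyond their intervals. By Arzelà–Ascoli they are precompact in $C_{\rm loc}L^2_{\rm loc}$. Each limit lies in $L^\infty\dot H^1$ and solves the Euclidean equation on the limiting interval.

In the linear case, uniqueness gives $R_ne^{is\Delta/N_n^2}f_n\to e^{is\Delta}f$. Fourier inversion in $s$ proves (i) in $L^2_{\rm loc}$, and Bernstein's inequality makes the convergence locally uniform.

In (ii), the limit $\tilde U$ lies in $L^{10}_{t,x}$ by Fatou's lemma. Let $U$ be the global solution with $U(0)=\tilde U(0)$. The difference $w=\tilde U-U$ has zero data and forcing in $L^\infty L^{6/5}$. By the endpoint Strichartz estimate, $w\in L^{10/3}_{t,x}$ on bounded intervals. Strichartz also gives
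$$\|w\|_{L^{10/3}_{t,x}}\lesssim(\|U\|_{L^{10}_{t,x}}^4+\|\tilde U\|_{L^{10}_{t,x}}^4)\|w\|_{L^{10/3}_{t,x}}.$$
Applying this on successive short intervals shows $w=0$. ∎

*Proof of Proposition 3.1.* Suppose $u_n$ are solutions on $I_n=[0,T_n]$ with $T_n\to0$, $\|u_n\|_{L^\infty H^1}\le A$ and $\Theta_\delta(u_n;I_n)=B$. Since $\Theta_\delta$ is continuous in the endpoint, it suffices to bound $B$ in terms of $A$. By (2.11), $u_n$ is bounded in $V(I_n)$.

Call a frame *concentrating* if $t_n\in I_n$ and $N_n^{-1/2}|P_{N_n}u_n(t_n,x_n)|>\delta$. We pass to subsequences freely.

**Step 1: each concentration is visible in the initial data.** Take a concentrating frame, with limit $U$, and let $S_0=\lim N_n^2t_n\in[0,\infty]$. Define
$$U_-=\lim_{S\to S_0}e^{iS\Delta}U(-S).$$
Lemma 3.2 gives $\delta\lesssim\|U(0)\|_{\dot H^1}\le A$. Energy conservation then gives $\|U_-\|_{\dot H^1}\gtrsim\delta$. Choose $\psi\in C_c^\infty(\mathbb R^3)$ and a real $\chi\in C_c^\infty(0,\infty)$ with
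$$\|\chi(-\Delta)\psi\|_{\dot H^{-1}}\le1,\qquad\Big|\int\psi\,\chi(-\Delta)U_-\Big|\ge c\delta.$$
Define a free solution $v_n$ by
$$\langle f,v_n(t)\rangle_{H^1}=\int\psi\,R_n\big[\chi(-\Delta/N_n^2)e^{i(t_n-t)\Delta}f\big]\,dy.$$
By Lemma 3.2(i), $\limsup\|v_n\|_{H^1}\le1$. We claim that
$$\langle u_n(0),v_n(0)\rangle_{H^1}\to\int\psi\,\chi(-\Delta)U_-.\tag{3.1}$$

For finite $S_0$ this follows from Lemma 3.2. Let $S_0=\infty$. The same pairing at time $t_n-SN_n^{-2}$ has the required limit as $n\to\infty$ and then $S\to\infty$. By Duhamel's formula, (2.5) and (2.7), the two pairings differ by at most
$$C(A,B)\,\|Dv_n\|_{X([0,\,t_n-SN_n^{-2}])}.$$

The function $v_n(t)$ is the integral against $\bar\psi(y)\,dy$ of
$$N_n^{-1/2}e^{i(t-t_n)\Delta}(1-\Delta)^{-1}\chi(-\Delta/N_n^2)\,\delta_{\exp_{x_n}(y/N_n)}.$$
By (E), $|Dv_n|\le\lambda_{n,S}N_n^{3/2}$ on the interval in question, where $\lim_S\limsup_n\lambda_{n,S}=0$. Fix $R$ large and split the $X$ norm into three ranges.

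* The scales $K\le R$ contribute $o(1)$, by (2.2) and $T_n\to0$.
* The scales $N_n/R\le K\le RN_n$ contribute $O(R\lambda_{n,S}^{1/2})$, by (2.4).
* The other scales contribute $O(R^{-\sigma})$, by (2.4).

Letting $n$, $S$ and $R$ tend to infinity in that order proves (3.1).

**Step 2: there are few concentrations.** Call two frames *orthogonal* if
$$|\log(N_n/N_n')|+N_n^2|t_n-t_n'|+N_nd(x_n,x_n')\to\infty.\tag{3.2}$$
For orthogonal concentrating frames, $\langle v_n(0),v_n'(0)\rangle_{H^1}\to0$. If the first term diverges, the spectral supports are eventually disjoint. If it is bounded and the second diverges, use (E). If both are bounded, use (1.2).

By (3.1) and Bessel's inequality, any subsequence carries at most $A^2/(c\delta)^2$ pairwise orthogonal concentrating frames.

**Step 3: conclusion.** Pass to a subsequence carrying the largest possible number of such frames, with limits $U^1,\dots,U^J$. There is $R$ with the following property for large $n$. Every triple $(K,t,x)$ with $t\in I_n$ and $K^{-1/2}|P_Ku_n(t,x)|>\delta$ either has $K\le R$, or lies within distance $R$ of one of the frames in the sense of (3.2). Otherwise a diagonal argument would give one more orthogonal frame.

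The scales $K\le R$ contribute $O(R^2T_n)$ to $\Theta_\delta$. By Lemma 3.2, the rescaled dyadic pieces converge uniformly on the remaining regions. With homogeneous projections on $\mathbb R^3$, we obtain
$$B\le\sum_{j\le J}\sum_{K\in2^{\mathbb Z}}K^2\big|\{s:K^{-1/2}\|P_KU^j(s)\|_\infty>\delta/2\}\big|.$$
By Bernstein and Chebyshev, this is at most
$$C\delta^{-10}\sum_{j,K}\|P_KU^j\|_{L^{10}_{t,x}}^{10}\lesssim\delta^{-10}\sum_j\|U^j\|_{L^{10}_{t,x}}^{10}\lesssim A^2\delta^{-12}C(A)^{10}.$$
This bound depends only on $A$. ∎

## 4. Verification of the hypotheses

By Dirichlet's lemma, choose a reduced fraction with $q\le N$ and $|t/2\pi-a/q|\le1/(qN)$. Put
$$g_N(t)=\big[q(1+N^2|t/2\pi-a/q|)\big]^{-1/2}\gtrsim N^{-1/2}.$$
Weyl's inequality [B1, Lemma 3.18], averaged over translates in $\theta$, gives
$$\sup_\theta\Big|\sum_k\beta_ke^{i(k\theta-tk^2)}\Big|\lesssim Ng_N(t)\tag{4.1}$$
whenever $\beta$ is supported in $|k|\lesssim N$ and $\|\hat\beta\|_{L^1(\mathbb T)}\lesssim1$.

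If $t_n\to0$ and $N_n^2|t_n|\to\infty$, then $g_{N_n}(t_n)\to0$. Otherwise $q$ and $N_n^2|t_n/2\pi-a/q|$ stay bounded along a subsequence. This forces $a=0$, a contradiction.

**Tori.** Hypothesis (S) is [KV, Theorem 1.1], which holds for all $p>10/3$. Hypothesis (E) follows from
$$k_N(t)\lesssim\prod_{j=1}^3g_N(t/\ell_j^2).\tag{4.2}$$

**Zoll manifolds.** In dimension three, (S) is [H, Lemma 3.5], which holds for all $p>4$. We prove a kernel bound in dimensions $d=2,3$, with the period normalized to $2\pi$.

By [CdV], $-\Delta=\Lambda^2+R_0$ for commuting self-adjoint classical pseudodifferential operators. Here $R_0$ has order zero, and $\Lambda$ has principal symbol $|\xi|$ and spectrum in $\mathbb Z+\alpha$ for some $\alpha$. The spectral projections of $\Lambda$ are
$$\Pi_k=\frac1{2\pi}\int_0^{2\pi}e^{i\tau(k-\Lambda)}d\tau,\qquad k\in\mathbb Z+\alpha,$$
and the integrand is periodic.

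Locally in $(\tau,x,y)$, and modulo a smooth kernel, $e^{-i\tau\Lambda}$ is a finite sum of integrals $\int_{\mathbb R^d}e^{i\varphi}b\,d\xi$. The phase is homogeneous of degree one with $\partial_\tau\varphi<0$, and $b$ is a classical symbol of order zero [Hö, §§25.3, 29.1].

Substitute $\xi=k\lambda\omega$ with $|\omega|=1$, and apply stationary phase in $(\tau,\lambda)$. The phase $\tau+\lambda\varphi(\tau,x,y,\omega)$ has Hessian determinant $-(\partial_\tau\varphi)^2\ne0$. Hence
$$\Pi_k(x,y)=k^{d-1}\int e^{ik\tau}d\mu_{x,y}(\tau)+O(k^{d-2}),$$
where the measures $\mu_{x,y}$ are independent of $k$ and have uniformly bounded total variation.

Since $R_0$ has order zero and commutes with $\Delta$, we have $\|R_0^jP_K\|_{L^\infty\to L^\infty}\le C^{j+1}$. So $e^{-itR_0}P_K$ is uniformly bounded on $L^\infty$ for bounded $t$. Now (4.1) gives $\|e^{it\Delta}P_K\|_{L^1\to L^\infty}\lesssim K^{d-1}Ng_N(t)$ for $K\lesssim N$. Summing over $K$,
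$$\|e^{it\Delta}P_{\le2N}\|_{L^1\to L^\infty}\lesssim N^dg_N(t)\qquad(|t|\lesssim1).$$
This proves (E) when $d=3$.

**A Zoll surface times a circle of radius $\ell$.** The last bound gives $k_N(t)\lesssim g_N(t)g_N(t/\ell^2)$, hence (E).

On a Zoll surface, Huang and Sogge [HuS] prove $\|e^{it\Delta}f\|_{L^{14/3}_{t,x}}\lesssim\|f\|_{H^{1/7+\epsilon}}$ on unit time intervals. Bernstein and Plancherel on the circle, followed by Minkowski, give (S) for $p=14/3$ with a loss $N^\epsilon$. We remove the loss by the method of [B1, KV].

Fix $14/3<b<p<5$ and a small $c>0$. Let $u=e^{it\Delta}P_Nf$ with $\|f\|_2=1$ and $N$ large. The estimate with loss controls $\iint|u|^p$ on the set $|u|\le N^{3/2-c}$. For $\lambda>N^{3/2-c}$, put $\Omega=\{|u|>\lambda\}$ and $G=1_\Omega u/|u|$. Then
$$\lambda^2|\Omega|^2\le\iint|\langle e^{i(t-s)\Delta}P_N^2G(s),G(t)\rangle|\,ds\,dt.$$
Let $g(t)=\max(g_N(t),g_N(t/\ell^2))$. The times with $g(t-s)\le N^{-2c}$ can be absorbed on the left. At the other times, the operator has $L^{b'}\to L^b$ norm $\lesssim N^{3-6/b}g^{2-4/b}$.

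By [KV, Lemmas 2.5 and 2.8], convolution with the indicator of the $h$-neighbourhood of the fractions with denominator $\sim Q$ has local $L^{b'}_t\to L^b_t$ norm $\lesssim(Q^{1+\epsilon}h)^{2/b}$. This holds for $h\ge N^{-2}$ and $QhN^2\lesssim N^{4c}$, with $\epsilon\to0$ as $c\to0$. Since $b>4$, summing over dyadic $Q$ and $h$ gives
$$\sum_{Q,h}(QhN^2)^{2/b-1}(Q^{1+\epsilon}h)^{2/b}\lesssim N^{-4/b}.$$
Thus $\lambda^2|\Omega|^2\lesssim N^{3-10/b}|\Omega|^{2/b'}$, that is, $|\Omega|\lesssim\lambda^{-b}N^{3b/2-5}$. Integrating against $\lambda^{p-1}d\lambda$ over $\lambda\lesssim N^{3/2}$ proves (S). This completes the proof of Theorem 1.

## 5. Estimates on tori

From now on $M$ is a rectangular torus, and implicit constants may depend on $A$. By time reversal we consider only positive times. Put
$$y_K(u;J)=K^{1/6}\|P_Ku\|_{L^3(J;L^\infty)},$$
and write $y_K(J)$ when $u$ is the solution.

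From (4.2) and $\sum_qq^{1-33/16}<\infty$, we get $\int_Jk_K^{11/8}\lesssim K^{-2}$ on every unit interval. The $TT^*$ argument and Young's inequality give, for $|J|\le1$,
$$K^{2/q-1/2}\|P_Ke^{it\Delta}f\|_{L^q(J;L^\infty)}\lesssim\|P_Kf\|_{H^1},\qquad11/4\le q\le\infty.\tag{5.1}$$
Since $\rho<3$, the atomic decomposition yields $\sum_Ky_K(v;J)^3\lesssim\|v\|_{V(J)}^3$. Theorem 1 and (2.5) with $q=3$ now bound $u$ in $L^4L^\infty$, and hence $F(u)$ in $L^1H^1$. By Duhamel's formula and Minkowski's inequality,
$$\|u\|_{L^4(J;L^\infty)}+\|F(u)\|_{L^1(J;H^1)}+\sum_Ky_K(J)^2\lesssim1\qquad(|J|\le1).\tag{5.2}$$

By Gronwall's inequality, each $H^s$ norm grows by at most a bounded factor per unit time. We may therefore compute with smooth solutions and pass to limits using Theorem 1.

Since $P_KF(P_{\le K/64}u)=0$, we have $\|P_KF(u)\|_2\lesssim\|u\|_\infty^4\|P_{>K/64}u\|_2$. So, for $|J|\le1$ and $q\ge11/4$,
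$$K^{2/q-1/2}\|P_Ku\|_{L^q(J;L^\infty)}\lesssim\min\big(1,\ K\sup_J\|P_{>K/64}u\|_2\big).\tag{5.3}$$

Given $L$, put $u_{\rm lo}=P_{\le L}u$ and $u_{\rm hi}=P_{>L}u$. Then
$$F(u)=W_1u+W_2\bar u-4F(u_{\rm lo})+G,\qquad W_1=3|u_{\rm lo}|^4,\quad W_2=2|u_{\rm lo}|^2u_{\rm lo}^2,\tag{5.4}$$
where every monomial in $G$ has at least two high factors.

The potentials $W_j$ have frequencies $\le8L$ and size $O(L^2)$. Bernstein's inequality and $\|F(u)\|_{3/2}\lesssim\|u\|_\infty$ give $\|\partial_tu_{\rm lo}\|_\infty\lesssim L^2\|u\|_\infty$. Hence
$$\int_J\big(\|\partial_tW_j\|_\infty+\|\nabla^2W_j\|_\infty\big)dt\lesssim L^2\qquad(|J|\le1).$$

If $(i\partial_t+\Delta)z=H$, direct differentiation gives
$$(\Delta z)^2=\tfrac12(i\partial_t-\Delta)(\nabla z\cdot\nabla z)+\sum_{j,k}\partial_j\partial_k(\partial_jz\,\partial_kz)-\nabla z\cdot\nabla H.$$
Integrating by parts, we obtain for $|J|\le1$
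$$\Big|\int_J\!\int\overline{W_2}\,(\Delta z)^2\Big|\lesssim L^2\big(\|\nabla z\|_{L^\infty L^2}+\|\nabla H\|_{L^1L^2}\big)^2.\tag{5.5}$$

The next lemma follows the high–low idea of [B2, D].

**Lemma 5.1.** *Let $s>1$, let $T\ge1$ be an integer, and put $\Gamma=\sum_K\min(1,K/L)^\sigma y_K([0,T])^3$. Then*
$$\sup_{[0,T]}\|u\|_{H^s}\lesssim\big(\|u_0\|_{H^s}+(LT)^{C_s}\big)e^{C\Gamma},$$
*where $C_s$ depends only on $s$.*

*Proof.* Let $Y^2=\|u\|_2^2+\||\nabla|^su\|_2^2$, and let $\Gamma_m$ be the contribution of $[m,m+1]$ to $\Gamma$. On that interval $Y\lesssim Y(m)$. Insert (5.4) into
$$\tfrac d{dt}Y^2=2\operatorname{Im}\langle|\nabla|^sF(u),|\nabla|^su\rangle.$$

The product estimate gives $\|G\|_{H^s}\lesssim\|u\|_\infty^3\|u_{\rm hi}\|_\infty Y$. By (2.6), $G$ contributes $O(\Gamma_mY(m)^2)$. The term $F(u_{\rm lo})$ contributes $O(L^{C_s})$.

The commutators $[|\nabla|^s,W_j]$ map $H^{s-1}$ to $L^2$ with norm $O(L^{C_s})$. The leading $W_1$ term vanishes because $W_1$ is real. The leading $W_2$ term is $O(L^2\sup\|u\|_{H^{s-1}}^2)$, by (5.5) with $\Delta z=|\nabla|^su$.

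Since $\|u\|_{H^{s-1}}\lesssim Y^{1-1/s}$, Young's inequality gives
$$\sup_{[m,m+1]}Y^2\le(1+C\Gamma_m+T^{-1})Y(m)^2+C(LT)^{C_s}.$$
Iteration proves the lemma. ∎

## 6. Proof of Theorem 2

We find a frequency across which almost no energy passes. The underlying idea, that mass conservation obstructs a fast cascade, comes from [CKSTT]. To measure the energy below frequency $N>0$, we use the Moreau envelope
$$\Phi_N(u)=\min_{v\in H^1}\Big\{E(v)+\tfrac12N^2\|u-v\|_2^2\Big\}.$$
It is nondecreasing in $N$ and lies in $[0,E(u)]$.

Let $v$ be the minimizer and put $w=u-v$. Since $E$ is convex, $\Phi_N$ is $C^1$ on $L^2$ with gradient $N^2w$ [M]. Also
$$-\Delta v+F(v)=N^2w,\qquad\|\nabla^2v\|_2\lesssim N^2\|w\|_2.\tag{6.1}$$
The estimate follows from difference quotients and the monotonicity of $F$.

Let $N\ge1$. Using $v$ as a competitor for $\Phi_{N/2}$ gives
$$N^2\|P_{>N}u\|_2^2\lesssim N^2\|w\|_2^2\lesssim\Phi_N(u)-\Phi_{N/2}(u).\tag{6.2}$$
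Strong convexity of the minimized functional gives
$$\|P_{>N}u\|_{H^1}^2\lesssim\|\nabla w\|_2^2+N^2\|w\|_2^2\le2(E(u)-\Phi_N(u)).\tag{6.3}$$

Convexity also gives $E(u)-\Phi_N(u)\le\operatorname{Re}\langle-\Delta u+F(u),w\rangle$. Here $\|w\|_{H^1}+N\|w\|_2\lesssim1$, so $w\rightharpoonup0$ and $\Phi_N(u)\to E(u)$ as $N\to\infty$. For $1<s\le5/4$, the Hölder and Sobolev inequalities give
$$E(u)-\Phi_N(u)\lesssim\|u\|_{H^s}\|w\|_{H^{2-s}}\lesssim N^{1-s}\|u\|_{H^s}.\tag{6.4}$$

Along a solution, (6.1) implies $\frac d{dt}\Phi_N(u)=N^2\int(|u|^4-|v|^4)\operatorname{Im}(v\bar w)$. Expanding $u=v+w$,
$$\frac d{dt}\Phi_N(u)=N^2\int\Big[\operatorname{Im}\big(2|v|^2v^2\bar w^2\big)+O\big(|v|^3|w|^3+|v||w|^5\big)\Big].\tag{6.5}$$

**Proposition 6.1.** *There is $C_0=C_0(M,A)$ with the following property. For integers $T\ge1$, $n\ge C_0T^{4/7}$ and $j_0\ge n$, there is an integer $j\in[j_0,j_0+n)$ such that $\Phi_{2^j}(u(t))$ has oscillation at most $1/n$ on $[0,T]$.*

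*Proof.* Put $\eta=1/n$.

**Step 1: choice of scale.** For $j\in\mathbb Z$, define
$$\mu_j=\min_{[0,T]}\Phi_{2^j}(u(t)),\qquad\beta_{j,l}=\sum_Km(K,2^j\sqrt n)^{1/6}\,y_K([l,l+1])^2.$$
The sequence $\mu_j$ is bounded and nondecreasing. By (5.2), $\sum_j\beta_{j,l}\lesssim1$.

Apply the weak $(1,1)$ maximal inequality to $\mu_j-\mu_{j-1}$, and Chebyshev's inequality to $\sum_l\beta_{j,l}$. With large enough constants, each excludes fewer than $n/4$ indices. So some $j\in[j_0,j_0+n)$ satisfies
$$\mu_j-\mu_{j-k}\lesssim k\eta\quad(k\ge1),\qquad\sum_{l=0}^{T-1}\beta_{j,l}\lesssim T\eta.\tag{6.6}$$
Set $N=2^j$.

**Step 2: smallness near the minimum.** Let $J\subset[l,l+1]\subset[0,T]$ be an interval on which $\Phi_N(u)\le\mu_j+\eta$. Write $\|\cdot\|_{(q)}$ for the $L^q(J;L^\infty)$ norm.

For $K=2^{-k}N$ with $k\ge0$, we have on $J$
$$\Phi_K-\Phi_{K/2}\le\Phi_N-\mu_{j-k-1}\lesssim(k+1)\eta.$$
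So (6.2) and (5.3) give $N^2\|w\|_2^2\lesssim\eta$ and, for $q\ge3$,
$$K^{2/q-1/2}\|P_Ku\|_{(q)}\lesssim\eta^{1/2}\max\big((N/K)^{1/100},K/N\big).\tag{6.7}$$
For $K<64$ this is trivial, because $N\ge2^n$.

By (6.1), $w=w_0+h$ and $v=N^2(N^2-\Delta)^{-1}u-h$, where
$$w_0=-\Delta(N^2-\Delta)^{-1}u,\qquad h=(N^2-\Delta)^{-1}F(v).$$
Agmon's inequality and (6.1) give $\|v\|_\infty^4\lesssim\|v\|_{H^1}^2\|v\|_{H^2}^2\lesssim1+\eta N^2$. For $C_0$ large, it follows that
$$\|h\|_\infty\le N^{-2}\|v\|_\infty^5\le\tfrac12\|v\|_\infty.$$

Choose $L\sim N\eta^{11/8}$ in (5.4). Summing (6.7) and absorbing $h$,
$$\|v\|_{(q)}+\|u_{\rm lo}\|_{(q)}\lesssim\eta^{1/2}N^{1/2-2/q},\qquad9/2\le q\le\infty.\tag{6.8}$$
In particular $\|h\|_{(3)}\le N^{-2}\|v\|_{(15)}^5\lesssim\eta^{5/2}N^{-1/6}$. Define
$$\zeta=\eta^{1/2}+\sum_{K\ge N}(N/K)^{1/6}y_K(J).$$
Then (6.7) gives
$$N^{1/6}\|w\|_{(3)}\lesssim\zeta,\qquad N^{1/6}\|u_{\rm hi}\|_{(3)}\lesssim\zeta+\eta^{1/2}(N/L)^{53/300}\lesssim\zeta+\eta^{1/4}.\tag{6.9}$$

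Put $K_*=N\sqrt n$. For $K\ge N$ we have $y_K(J)\lesssim\min(1,K/K_*)$, so
$$(N/K)^{1/6}y_K(J)\lesssim\eta^{1/12}m(K,K_*)^{1/6}y_K(J)^{2/3}.$$
By Hölder's inequality,
$$\zeta^3\lesssim\eta^{3/2}+\eta^{1/4}\beta_{j,l}.\tag{6.10}$$

**Step 3: the flux.** Integrate (6.5) over $J$. By (6.8), (6.9) and $\zeta\ge\eta^{1/2}$, the error terms contribute at most a constant times
$$\eta\big(\|v\|_{(9/2)}^3\|w\|_{(3)}+\|v\|_{(\infty)}\|w\|_{(3)}^3\big)\lesssim\eta^{3/2}\zeta^3.$$

In the main term, first replace $2|v|^2v^2$ by $W_2$. Since $v-u_{\rm lo}=u_{\rm hi}-w$, the cost is at most a constant times
$$\eta\big(\|v\|_{(9/2)}+\|u_{\rm lo}\|_{(9/2)}\big)^3\|u_{\rm hi}-w\|_{(3)}\lesssim\eta^{3/2}\zeta^3+\eta^{11/4}.$$

Next replace $w$ by $w_0$. Since $\|v\|_6\lesssim1$, we have $\|h\|_2\lesssim N^{-2}\|v\|_\infty^2$. Hence $\|w\|_2+\|w_0\|_2\lesssim\eta^{1/2}/N$, and the cost is at most a constant times
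$$\eta^{1/2}N^{-1}\|u_{\rm lo}\|_{(6)}^4\|v\|_{(6)}^2\lesssim\eta^{7/2}.$$

Finally, (5.5) with $z=-(N^2-\Delta)^{-1}u$, together with (5.2), gives
$$N^2\Big|\iint W_2\bar w_0^2\Big|\lesssim(L/N)^2\sim\eta^{11/4}.$$
By (6.10), the change of $\Phi_N(u)$ across $J$ is therefore $O(\eta^{11/4}+\eta^{7/4}\beta_{j,l})$.

**Step 4: conclusion.** By (6.6), across any subinterval of $[0,T]$ on which $\Phi_N\le\mu_j+\eta$, the change is at most $CT\eta^{11/4}$. This is at most $\eta/2$ when $C_0$ is large. Start at a time where $\Phi_N=\mu_j$. By continuity in both time directions, $\Phi_N$ never reaches $\mu_j+\eta$. ∎

*Proof of Theorem 2.* We may assume $T$ is an integer. Take $n=\lceil C_0T^{4/7}\rceil$ and $N=2^j$ from Proposition 6.1. By (6.3) and energy conservation,
$$\sup_{[0,T]}\|P_{>N}u\|_{H^1}^2\lesssim E(u_0)-\Phi_N(u_0)+1/n.$$
Choosing $j_0=n$ gives $2^n\le N\le4^n$, which proves (a).

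For (b), choose $j_0=n+\lceil C\log(2+\|u_0\|_{H^s})\rceil$. By (6.4) with exponent $\min(s,5/4)$, the right side above is $O(1/n)$. The product rule and Bernstein's inequality give
$$\|F(u)-F(P_{\le N}u)\|_{H^1}\lesssim\|u\|_\infty^4\|P_{>N}u\|_{H^1}.$$
So (5.1) and Duhamel's formula give $\sum_{K\ge64N}y_K(J)^2\lesssim1/n$ on unit intervals $J\subset[0,T]$.

Apply Lemma 5.1 with $L\sim NT^{1/\sigma}$. Then
$$\Gamma\lesssim Tn^{-3/2}+T(N/L)^\sigma\lesssim T^{1/7},\qquad LT\le(2+\|u_0\|_{H^s})^Ce^{CT^{4/7}}.$$
This proves (b). ∎

## 7. Proof of Theorem 3

As in [D, DGG], we use the absence of refocusing over long times. The new step is to restart the Duhamel formula after short windows on which the nonlinearity is small.

There is $\gamma_0>0$ such that
$$k_K(t)\lesssim K^{-\gamma_0}\qquad\text{for }K^{-3/2}\le|t|\le K^{\gamma_0}.\tag{7.1}$$
Indeed, suppose $K$ is large and $g_K(t/\ell_j^2)\ge K^{-\gamma_0}$ for $j=1,2$. Then
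$$\frac t{2\pi\ell_j^2}=\frac{a_j}{q_j}+O(K^{2\gamma_0-2}),\qquad q_j\le K^{2\gamma_0},\quad0<|a_j|\lesssim K^{3\gamma_0}.$$
Taking the ratio approximates $\ell_1^2/\ell_2^2$ to within $O(K^{C\gamma_0-2})$ by a fraction with denominator $O(K^{5\gamma_0})$. This is impossible for small $\gamma_0$.

It follows that $\int_{-T}^Tk_K^{3/2}\lesssim K^{-2}(1+TK^{-\gamma_0/8})$ for $T\le K^{\gamma_0}$. By $TT^*$,
$$y_K(e^{it\Delta}f;[0,T])\lesssim\|P_Kf\|_{H^1}\qquad(T\le K^{\gamma_0/8}).\tag{7.2}$$

**Proposition 7.1.** *There is $\gamma=\gamma(M)>0$ such that, for every $N$, with $\omega_K=m(K,N)^{\sigma/6}$,*
$$y_N([0,N^\gamma])\lesssim\sum_K\omega_K\|P_Ku_0\|_{H^1}+N^{-\gamma}.$$

*Proof.* By (5.2) we may assume $N$ is large. Put $T=N^\gamma$. Use (5.4) with $L\sim N^{c_0}$, where $c_0$ is a small absolute constant. Below, $c>0$ may change from line to line but is independent of $A$ and of the small parameter $\gamma$.

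By (5.2) and the pigeonhole principle, choose $t_0=0$ and $t_l\in[l/2,l/2+1/4]$ for $l\ge1$, with
$$\int_{t_l-1/N}^{t_l}\|u\|_\infty^4dt\lesssim N^{-1}.\tag{7.3}$$
Put $I_l=[t_l,t_{l+1}]$ for $0\le l\le2T$. Let $\theta(0)=0$, let $\theta'(t)$ be the spatial mean of $W_1$, and put $H=(W_1-\theta')u+W_2\bar u$.

For $K\ge N^{3/4}$ we have $P_KF(u_{\rm lo})=0$. So on $I_l$,
$$e^{i\theta}P_Ku=P_Ke^{it\Delta}u_0-i\int_{t_l}^te^{i(t-s)\Delta}e^{i\theta(s)}P_KG\,ds-iP_K\mathcal R,\tag{7.4}$$
where
$$\mathcal R=\int_0^te^{i(t-s)\Delta}e^{i\theta(s)}H\,ds+\int_0^{t_l}e^{i(t-s)\Delta}e^{i\theta(s)}G\,ds.$$

The structure of $G$ gives
$$|DG|\lesssim(|u_{\rm lo}|+|u_{\rm hi}|)^3|u_{\rm hi}|\,(|Du_{\rm lo}|+|Du_{\rm hi}|).$$
Apply (2.6). Estimate each resulting term either by (2.7) or by placing $a_{K'}$ in $L^\infty_x$. For $|J|\le1$ and $\|v\|_{L^\infty H^1}\lesssim1$, this gives
$$\int_J\!\int|DG||Dv|\lesssim\sum_{K'}\min(1,K'/L)^\sigma\min\big(y_{K'}(J)^3,X_{K'}(Dv)\big).\tag{7.5}$$

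**Step 1: the remainder is small.** We claim that, on $I_l$,
$$K^{-1/2}\|P_K\mathcal R\|_\infty\lesssim T^2N^{-c}.\tag{7.6}$$

*The $H$ term.* Write $\hat u(s,\xi)=e^{-is|\xi|^2}f(s,\xi)$ and put
$$f^*(\xi)=|f(0,\xi)|+\int_0^{T+2}|\partial_sf(s,\xi)|\,ds.$$
By (5.2), $\|\langle\xi\rangle f^*\|_{\ell^2}\lesssim T$. Each Fourier coefficient of $e^{i\theta}W_j$ has size $O(L^2)$ and total variation $O(TL^2)$.

Let $\xi$ be the output frequency and $\xi'$ the frequency of the potential. The time phase $\Omega$ is either $|\xi|^2-|\xi-\xi'|^2$ with $\xi'\ne0$, or $|\xi|^2+|\xi-\xi'|^2$. Integration by parts bounds the time integral by
$$CTL^2\langle\Omega\rangle^{-1}f^*(\pm(\xi-\xi')).$$
In both cases $\sum_{|\xi|\sim K}\langle\Omega\rangle^{-2}\lesssim K^2$. In the first case, sum first along a coordinate in which $\xi'$ is nonzero. By Cauchy–Schwarz and summation over $\xi'$, the contribution to (7.6) is $O(T^2L^5K^{-1/2})$.

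*The $G$ term on $[t_l-1/N,t_l]$.* Since $\|G\|_{H^1}\lesssim\|u\|_\infty^4$, this contributes $O(N^{-1})$ by (7.3).

*The $G$ term on $[0,t_l-1/N]$.* Its normalized value at $(t,x)$ is $\int\langle e^{i\theta}G,v\rangle_{H^1}ds$, where
$$v(s)=K^{-1/2}e^{i(s-t)\Delta}(1-\Delta)^{-1}P_K\delta_x.$$
Here $K^{-3/2}\le t-s\le K^{\gamma_0}$. By (7.1), the bound (2.4) applies to $v$, at frequency $K$, with $\lambda=N^{-c}$. Then (7.5) gives $O(L^{-\sigma/2}+N^{-c})$ per unit interval. This proves (7.6).

The forcing terms in $\mathcal R$ have $L^1H^1$ norm $O(T)$. Interpolating (7.6) with (5.1) at $q=11/4$ gives
$$y_K(\mathcal R;I_l)\lesssim T^2N^{-c}.$$

**Step 2: a linear bound on each $I_l$.** Let $J\subset I_l$ be an interval. Use (2.9), (7.5), Lemma 2.1 and $\min(y^3,x)\le y^2x^{1/3}$ to get
$$\|\mathcal I(1_Je^{i\theta}P_KG)\|_{V(I_l)}\lesssim N^{-c}+\sum_{K'}m(K,K')^{\sigma/3}y_{K'}(J)^2.$$

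Define
$$z(J)=\sum_K\omega_Ky_K(J),\qquad z_l^{\rm lin}=\sum_{K\ge N^{3/4}}\omega_Ky_K(e^{it\Delta}u_0;I_l).$$
The frequencies $K<N^{3/4}$ contribute $O(N^{-c})$ to $z(J)$.

Given $\epsilon>0$, use (5.2) to split $I_l$ into $O(\epsilon^{-3})$ consecutive intervals $J_1,J_2,\dots$ on each of which $\sum_Ky_K^3\le\epsilon^3$. Since $\sum_K\omega_Km(K,K')^{\sigma/3}\lesssim\omega_{K'}$, equation (7.4) gives
$$z(J_k)\le Cz_l^{\rm lin}+C(k+T^2)N^{-c}+C\epsilon\sum_{j\le k}z(J_j).$$
Fix $\epsilon=\epsilon(A)$ with $C\epsilon\le1/2$. Induction on $k$ yields
$$z(I_l)\lesssim z_l^{\rm lin}+T^2N^{-c}.$$

Take the $\ell^3$ norm in $l$ and use Minkowski's inequality and (7.2):
$$y_N([0,T])\lesssim\sum_K\omega_K\|P_Ku_0\|_{H^1}+T^3N^{-c}.$$
For small $\gamma$ this is the proposition. ∎

*Proof of Theorem 3.* Given an integer $T\ge1$, choose $L\sim T^{2/\min(\gamma,\sigma)}$, rounding up. Proposition 7.1 and Young's inequality give
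$$\sum_{K\ge L^{1/2}}y_K([0,T])^3\lesssim1.$$
By (5.2), the frequencies $K<L^{1/2}$ contribute $O(TL^{-\sigma/2})=O(1)$ to $\Gamma$. Thus $\Gamma\lesssim1$, and Lemma 5.1 gives
$$\sup_{[0,T]}\|u\|_{H^s}\lesssim\|u_0\|_{H^s}+T^\kappa,$$
with $\kappa$ depending only on $M$ and $s$. Times $|t|\le1$ are covered by (5.2) and Gronwall's inequality. ∎
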